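# Instance optimality of Dörfler marking for conforming and polytopic discontinuous Galerkin methods

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the standard adaptive loop for the Poisson problem, with a residual estimator and Dörfler marking, is instance optimal. Up to constants, its total error at every step is no larger than that of the best mesh with a comparable number of elements. This holds in every dimension $d\ge2$, for every polynomial degree and for every bulk parameter $\theta<1$. It covers conforming Lagrange elements on bisection meshes. It also covers the symmetric interior penalty method with any coercive penalty, on bisection meshes and on polytopic meshes with arbitrarily many, arbitrarily small faces. Along the way we obtain two-sided a posteriori bounds whose constants do not depend on the number or size of the faces.

## 1. Introduction

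An adaptive method is *rate optimal* if its error decays like $N^{-s}$ whenever the best error with $N$ elements does. It is *instance optimal* if, for every right-hand side, its error after adding $CN$ elements is at most $C$ times the best error achievable by adding $N$ elements. The second property is non-asymptotic and implies the first. In both, the error includes data oscillation.

The best previous results known to me are the following.

**Conforming methods.** Dörfler marking [9] is rate optimal for small bulk parameters [4, 20]. Diening and Storn [8] recently proved this for all $\theta<1$, and Li [18] proved rate optimality for maximum marking. For a loop without coarsening, instance optimality in dimension $d\ge 2$ is known only for $d=2$ and a specially modified maximum marking. This is due to Diening, Kreuzer and Stevenson [7], with extensions to higher degree [13] and to Crouzeix–Raviart elements [17].

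**Discontinuous Galerkin (dG) methods.** On standard meshes, linear convergence [15] and rate optimality [3] of the symmetric interior penalty method require a penalty larger than coercivity does. For all coercive penalties, Kreuzer and Georgoulis [16] proved convergence without a rate.

**Polytopic meshes.** Cangiani, Dong and Georgoulis [5] proved an a posteriori upper bound for dG that allows arbitrarily many small faces, assuming that a suitable auxiliary triangulation exists. Their lower bound for the flux jumps requires a bounded number of faces and degenerates as faces shrink. They suggest that the restriction on the faces may be unnecessary. The optimality theory for adaptive virtual elements [1] treats triangles with hanging nodes and large stabilization.

This paper proves three new results.

1. Dörfler marking is instance optimal in every dimension and for every $\theta<1$. This is new even for conforming linear elements in the plane.
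2. The adaptive dG method converges linearly and is instance optimal for every coercive penalty, including on polytopic meshes. It even matches every graded shape-regular polytopic mesh, whether or not the refinement rule can produce that mesh.
3. The estimator of [5] is reliable without an auxiliary triangulation. It is efficient without assumptions on the faces, provided oscillation is measured on slightly enlarged elements. Section 7 shows that efficiency can fail without the enlargement.

The proof uses neither quasi-orthogonality nor discrete reliability. We attach a mesh-independent number $b_K$ to every cell of the refinement tree. We then show that the indicators on any set of elements are controlled, up to an arbitrarily small remainder, by the $b_K$ of cells that are close to that set in position and in scale. Counting arguments finish the proof.

We treat the Poisson problem with homogeneous Dirichlet data and exact discrete solves. The constants are not explicit and may depend on the polynomial degree.

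## 2. Setting and results

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded connected polytopal Lipschitz domain. Fix a triangulation of $\partial\Omega$ and call its $(d-1)$-simplices the *facets* of $\Omega$. For $f\in L^2(\Omega)$, let $u\in H^1_0(\Omega)$ solve $-\Delta u=f$.

Fix $p\ge1$ and let $\mathbb P_p$ denote the polynomials of total degree at most $p$. We write $\|\cdot\|_D$ for the $L^2(D)$ norm and omit $D=\Omega$. For numbers $y_K$ indexed by cells, we put $y(S)=(\sum_{K\in S}y_K^2)^{1/2}$.

### Cells and meshes

Fix $L\ge2$. A *cell* is a set $K=\Phi(Q)\subset\Omega$, where $Q$ is an open cube and $\Phi:\mathbb R^d\to\mathbb R^d$ is $L$-bi-Lipschitz. Put $h_K=|K|^{1/d}$ and fix $x_K\in K$.

Nothing is assumed about the faces of a cell. A radial map shows that the elements of [5], which are star-shaped with respect to a ball of comparable size, are cells. The following facts are inherited from the cube.

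* **(C1)** We have $\operatorname{diam}K\approx h_K$ and $|\partial K|\lesssim h_K^{d-1}$. If $x\in\overline K$ and $t\lesssim h_K$, then $K\cap B(x,t)$ contains a ball of radius $\approx t$.
* **(C2)** If $w\in H^1(K)$ has mean zero, then $h_K^{-1}\|w\|_K+h_K^{-1/2}\|w\|_{\partial K}\lesssim\|\nabla w\|_K$. Moreover, $w$ has an extension in $H^1(\mathbb R^d)$ with $\|\nabla w\|_{\mathbb R^d}\lesssim\|\nabla w\|_K$.

By (C1), $\|q\|_K\approx h_K^{d/2}\sup_B|q|$ for $q\in\mathbb P_p$ and any ball $B$ of radius $\approx h_K$ at distance $\lesssim h_K$ from $K$. We use this and the resulting inverse inequalities without comment.

A *partition* is a finite family of disjoint cells covering $\Omega$ up to a null set. It is *graded* if $h_K\le Gh_{K'}$ whenever $K$ and $K'$ touch, meaning that their closures meet.

A *hierarchy* $\mathcal D$ consists of a graded partition $\mathcal T_0$ and all its descendants. Each $K\in\mathcal D$ is partitioned into at least two prescribed children, which are cells of volume at least $|K|/L$. After enlarging $L$, every graded partition is the root of a hierarchy: take the images of the dyadic subcubes of each $Q$.

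We consider two settings.

* **(P) Polytopic meshes.** The hierarchy is arbitrary and $G\ge G_0(d,L)$, with $G_0$ from Lemma 3.2. Refinement first subdivides the marked cells. Then, as long as there are touching cells with $h_K>Gh_{K'}$, it subdivides $K$.
* **(S) Simplicial meshes.** The meshes are conforming and are generated by newest vertex bisection from an initial mesh satisfying the matching condition of [21]. They are uniformly shape regular and graded.

In both settings, marking $\mathcal M_j\subset\mathcal T_j$ and refining to $\mathcal T_{j+1}$ gives
$$
\#\mathcal T_k-\#\mathcal T_0\le C_{\rm cl}\sum_{j<k}\#\mathcal M_j. \tag{2.1}
$$
For (S) this is proved in [2, 21]. For (P) it is Lemma 3.2.

### Discretization

Let $\Gamma=\bigcup_{K\in\mathcal T}\partial K$, and let $\mathbb P_p(\mathcal T)$ be the space of piecewise polynomials. For $v\in\mathbb P_p(\mathcal T)$, let $v_K$ be the polynomial on $\mathbb R^d$ that equals $v$ on $K$. The function $h$ equals $h_K$ on $K$. Derivatives of piecewise functions are taken cellwise.

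On $\Gamma\cap\Omega$, let $\{\cdot\}$ denote the average, and put
$$
[v]=v^+n^++v^-n^-,\qquad [\partial_nv]=\nabla v^+\cdot n^++\nabla v^-\cdot n^-.
$$
Let $[\nabla_tv]$ be the jump of the tangential gradient. On $\partial\Omega$, put $[v]=vn$, $[\nabla_tv]=\nabla_tv$ and $\{\nabla v\}=\nabla v$. Define
$$
a(v,w)=(\nabla v,\nabla w)-\int_\Gamma\big(\{\nabla v\}\cdot[w]+\{\nabla w\}\cdot[v]-\sigma[v]\cdot[w]\big),
$$
$$
|||v|||^2=\|\nabla v\|^2+\sum_{K\in\mathcal T}h_K^{-1}\|[v]\|_{\partial K}^2 .
$$

The dG method uses $V_{\mathcal T}=\mathbb P_p(\mathcal T)$. In setting (S) we also allow the conforming method, $V_{\mathcal T}=\mathbb P_p(\mathcal T)\cap H^1_0(\Omega)$. The only assumption on the penalty is that, for fixed $\sigma^*,\alpha>0$,
$$
0\le\sigma\le\sigma^*/h_K\ \text{ on }\partial K,\qquad a(v,v)\ge\alpha|||v|||^2\ \text{ for all }v\in V_{\mathcal T}. \tag{2.2}
$$
Penalties on different meshes need not be related. The discrete solution $u_{\mathcal T}\in V_{\mathcal T}$ satisfies $a(u_{\mathcal T},v)=(f,v)$ for all $v\in V_{\mathcal T}$.

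### Estimator and algorithm

Fix $\tau\in\{0,1\}$ and put
$$
R_K(f,v)^2=h_K^2\|f+\Delta v\|_K^2+h_K\|[\partial_nv]\|_{\partial K\cap\Omega}^2+h_K^{-1}\|[v]\|_{\partial K}^2+\tau h_K\|[\nabla_tv]\|_{\partial K}^2 .
$$
For $\tau=0$ this is the classical residual indicator. For $\tau=1$ it is equivalent to the indicator of [5], including its data term. We write $R(f,v;S)$ for its $\ell^2$ norm over $S$. Let
$$
\operatorname{osc}_K=h_K\min_{g\in\mathbb P_p}\|f-g\|_{D_K}.
$$

* In setting (S), $D_K=K$ and $\eta_K=R_K(f,u_{\mathcal T})$. Note that $\operatorname{osc}_K\le\eta_K$.
* In setting (P), fix any $\kappa>0$. Then $D_K=\{x\in\Omega:\operatorname{dist}(x,K)<\kappa h_K\}$ and $\eta_K^2=R_K(f,u_{\mathcal T})^2+\operatorname{osc}_K^2$.

**Algorithm.** Fix $\theta\in(0,1)$ and $C_{\rm mark}\ge1$. For $k=0,1,\dots$:

1. Compute $u_k=u_{\mathcal T_k}$ and its indicators. Write $\eta_k(S)$ for their $\ell^2$ norm over $S\subset\mathcal T_k$, and $\eta_k=\eta_k(\mathcal T_k)$.
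2. Choose $\mathcal M_k\subset\mathcal T_k$ with $\eta_k(\mathcal M_k)\ge\theta\eta_k$, of cardinality at most $C_{\rm mark}$ times the smallest possible.
3. Refine to obtain $\mathcal T_{k+1}$.

Our benchmark for a partition $\mathcal P$ is the best broken error plus oscillation:
$$
E(\mathcal P)^2=\sum_{K\in\mathcal P}E_K^2,\qquad E_K^2=\min_{q\in\mathbb P_p}\|\nabla(u-q)\|_K^2+\operatorname{osc}_K^2 .
$$
No piecewise polynomial of degree $p$ on $\mathcal P$ has a smaller total error.

Constants may depend on $\Omega,p,L,G,\kappa,\alpha,\sigma^*$. In statements about the algorithm they may also depend on $\theta,C_{\rm mark},C_{\rm cl}$. They never depend on $f$, on $k$, or on the number or size of the faces of the cells.

**Theorem 1.** In settings (P) and (S) there are $C<\infty$ and $\rho<1$ such that the following hold for all $k,n\ge0$.

**(a)** $\eta_k\approx|||u-u_k|||+\operatorname{osc}(\mathcal T_k)\approx E(\mathcal T_k)$.

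**(b)** *Linear convergence:* $\eta_{k+n}\le C\rho^n\eta_k$.

**(c)** *Instance optimality:* for every partition $\mathcal P\subset\mathcal D$, graded or not,
$$
\#\mathcal T_k-\#\mathcal T_0\ge C(\#\mathcal P-\#\mathcal T_0)\quad\Longrightarrow\quad|||u-u_k|||+\operatorname{osc}(\mathcal T_k)\le C\,E(\mathcal P).
$$

**(d)** *Comparison with arbitrary meshes:* the same error bound holds for every graded partition $\mathcal P$ into arbitrary cells, provided $\#\mathcal T_k-\#\mathcal T_0\ge C\,\#\mathcal P$. Here $E(\mathcal P)$ is formed with the enlarged sets $D_K$ of setting (P).

For the conforming method, (a) and (b) are known [4, 22].

**Theorem 2.** Let $\mathcal T$ be any graded partition, with $D_K$ and $\eta_K$ as in setting (P). Then $|||u-u_{\mathcal T}|||\lesssim\eta(\mathcal T)$. Moreover, for every $v\in\mathbb P_p(\mathcal T)$ and $K\in\mathcal T$,
$$
h_K\|f+\Delta v\|_K+h_K^{1/2}\|[\partial_nv]\|_{\partial K\cap\Omega}+h_K^{1/2}\|[\nabla_tv]\|_{\partial K}\lesssim\|\nabla(u-v)\|_{\omega(K)}+\operatorname{osc}(\omega(K)),
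$$
where $\omega(K)$ is the patch defined after Lemma 3.1.

## 3. Geometric preliminaries

We use these standard properties of a polytopal Lipschitz domain, at scales $t\lesssim1$.

* **(Ω1)** Any $x,y\in\Omega$ are joined in $\Omega$ by a curve of length $\lesssim|x-y|$. If $|x-y|\lesssim t$ and both points have distance $\gtrsim t$ from $\partial\Omega$, the curve can be chosen at distance $\gtrsim t$ from $\partial\Omega$.
* **(Ω2)** Sufficiently close points $x,y\in\partial\Omega$ are joined in $\partial\Omega$ by a curve of length $\lesssim|x-y|$.
* **(Ω3)** If $x$ lies in a facet $F$, then $B(x,t)$ contains a ball of radius $\approx t$ whose intersection with $\Omega$ is a half-ball with flat side in $F$.

**Lemma 3.1.** There is $G'$ such that any two cells of a graded partition satisfy $h_K\le G'(h_{K'}+\operatorname{dist}(K,K'))$.

*Proof.* Put $t=h_{K'}+\operatorname{dist}(K,K')$ and join $K'$ to $K$ by a curve in $\Omega$ of length $\lesssim t$. Among the cells whose closures meet the curve there is a chain of distinct, successively touching cells from $K'$ to $K$. By (C1) and a volume count, at most $n_0\lesssim1$ of them have size larger than $t$. Hence $h_K\le G^{n_0}t$. ∎

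Fix $t_0\in(0,1/(2G')]$, with $t_0\le\kappa$ in setting (P). Let
$$
N_K=\{x\in\Omega:\operatorname{dist}(x,K)<t_0h_K\},
$$
and let $\omega(K)$ denote the set of cells of $\mathcal T$ that meet $N_K$, or their union. By Lemma 3.1 these cells have size $\approx h_K$. So each patch contains boundedly many cells, and each cell lies in boundedly many patches.

Call a family of points $(x_\lambda,s_\lambda)\in\mathbb R^d\times(0,\infty)$ *sparse* if, for all $t>0$ and $A\ge1$, every ball of radius $At$ contains $x_\lambda$ for at most $CA^d$ indices with $s_\lambda\in[t,2t]$.

The family $(x_K,h_K)_{K\in\mathcal D}$ is sparse. Indeed, two cells of $\mathcal D$ are nested or disjoint, and a child has at most $1-1/L$ times the volume of its parent. So the cells with $h_K\in[t,2t]$ have bounded overlap.

**Lemma 3.2.** In setting (P), if $G\ge G_0(d,L)$, refinement terminates and (2.1) holds. The constant $C_{\rm cl}$ depends only on $d$, $L$ and $c_0=\min_{\mathcal T_0}h_K/\max_{\mathcal T_0}h_K$.

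*Proof.* We adapt the charging argument of [2]. We first claim that every cell $K$ subdivided in step $j$ has a cell $\mu(K)\in\mathcal M_j$ with
$$
h_{\mu(K)}\le h_K,\qquad\operatorname{dist}(K,\mu(K))\le h_K .
$$
For marked $K$, take $\mu(K)=K$. Otherwise $K$ touches a cell $K'$ with $h_K>Gh_{K'}$. Since $\mathcal T_j$ is graded, $K'\notin\mathcal T_j$. So its parent $K''$ was subdivided earlier in this step, and $h_{K''}\le L^{1/d}h_K/G$. By induction, $\mu(K)=\mu(K'')$ works if $G\ge G_0(d,L)$. The claim bounds the sizes of subdivided cells from below, so refinement terminates.

Now let $K$ be subdivided before step $k$. Put $M_0=\mu(K)$ and $M_{i+1}=\mu(\text{parent of }M_i)$, until a cell of $\mathcal T_0$ is reached. These cells were marked at strictly decreasing times, so they are distinct. They satisfy
$$
h_{M_{i+1}}+\operatorname{dist}(M_i,M_{i+1})\lesssim h_{M_i}.
$$
The last one has size at least $c_0h_K$. Let $l$ be the first index with $\sum_{i\le l}h_{M_i}\ge c_0h_K$. Then $h_{M_i}+\operatorname{dist}(K,M_i)\le Ah_K$ for all $i\le l$, with $A=A(d,L)$.

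Let every $M\in\bigcup_{j<k}\mathcal M_j$ pay $h_M/h_K$ to each $K\in\mathcal D$ with $h_M+\operatorname{dist}(K,M)\le Ah_K$. By sparseness and a geometric sum, $M$ pays $\lesssim1$ in total. Every subdivided cell receives at least $c_0$ and has at most $L$ children. This proves (2.1). ∎

The next estimate is an $L^2$ case of Dorronsoro's inequality [10].

**Lemma 3.3.** For a sparse family, fixed $A\ge1$ and $z\in H^1(\mathbb R^d)$,
$$
\sum_\lambda s_\lambda^{-2}\min_{q\in\mathbb P_1}\|z-q\|^2_{B(x_\lambda,As_\lambda)}\lesssim\|\nabla z\|_{\mathbb R^d}^2 .
$$

*Proof.* Let $z^j$ be the part of $z$ with frequencies $|\xi|\le2^j$. The balls with $s_\lambda\in[2^{-j},2^{1-j})$ have bounded overlap. By the Bramble–Hilbert lemma, they contribute
$$
\lesssim4^j\|z-z^j\|_{\mathbb R^d}^2+4^{-j}\|D^2z^j\|_{\mathbb R^d}^2 .
$$
Sum over $j\in\mathbb Z$ and apply Plancherel's theorem. ∎

## 4. A posteriori estimates that do not depend on the faces

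Throughout this section, $\mathcal T$ is graded and $v\in\mathbb P_p(\mathcal T)$. For piecewise $H^1$ functions $\varphi$, integration by parts gives
$$
\begin{aligned}
\operatorname{Res}(v;\varphi)&:=(f,\varphi)-(\nabla v,\nabla\varphi)+\int_\Gamma(\{\nabla v\}-\sigma[v])\cdot[\varphi]\\
&=(f+\Delta v,\varphi)-\int_{\Gamma\cap\Omega}[\partial_nv]\{\varphi\}-\int_\Gamma\sigma[v]\cdot[\varphi].
\end{aligned}\tag{4.1}
$$
For piecewise $C^1$ functions we have $(f,\varphi)-a(v,\varphi)=\operatorname{Res}(v;\varphi)+\int_\Gamma\{\nabla\varphi\}\cdot[v]$. Hence
$$
|(f,\varphi)-a(v,\varphi)|\lesssim\sum_KR_K(f,v)\langle\varphi\rangle_K,\qquad\langle\varphi\rangle_K:=h_K^{d/2-1}\sup_K\big(|\varphi|+h_K|\nabla\varphi|\big). \tag{4.2}
$$
For $\varphi\in C^2_c(\Omega)$, integration by parts also gives
$$
(f,\varphi)-a(v,\varphi)=(f,\varphi)+(v,\Delta\varphi)=(v-u,\Delta\varphi). \tag{4.3}
$$

**Lemma 4.1.**

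(i) For $q,g\in\mathbb P_p$, we have $h_K\|g+\Delta q\|_K\lesssim h_K^{-1}\|u-q\|_K+h_K\|f-g\|_K$.

(ii) Let a hyperplane $H$ halve a ball $B$ of radius $s$. Suppose that $B\cap\Omega$ is either $B$ or one of its halves, and that $w$ lies in $\mathbb P_p$ on each half. In the first case, let $J_0,J_1$ be the jumps of $w$ and $\partial_nw$ across $H$. In the second, let $J_0$ be the trace of $w$ from $\Omega$ and put $J_1=0$. Then
$$
s^{-1/2}\|J_0\|_{B\cap H}+s^{1/2}\|J_1\|_{B\cap H}\lesssim s^{-1}\|u-w\|_{B\cap\Omega}+s\|f+\Delta w\|_{B\cap\Omega}.
$$

*Proof.* (i) We have $(f+\Delta q,\varphi)=(q-u,\Delta\varphi)$ for $\varphi\in C_c^\infty(K)$. Take $\varphi=\chi(g+\Delta q)$, where $\chi$ is a bump function on a ball of radius $\approx h_K$ in $K$.

(ii) Let $\varphi\in C_c^\infty(B)$, with $\varphi|_H=0$ in the second case. Green's formula gives
$$
(u-w,\Delta\varphi)+(f+\Delta w,\varphi)=\int_H(\pm J_1\varphi\pm J_0\,\partial_n\varphi).
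$$
Extend $J_0,J_1$ constantly in the normal direction. Let $\chi$ be a radial bump on $B$ and $t$ the signed distance to $H$. Test with $t\chi J_0$, which vanishes on $H$, and with $\chi J_1$, whose normal derivative vanishes on $H$. Scaling and equivalence of norms on polynomials give the claim. ∎

The next lemma replaces face bubble functions. It compares the polynomials on nearby cells without using their interface.

**Lemma 4.2 (rigidity).** Let $D_K$ be as in setting (P). There is $t_1\in(0,t_0)$ such that $\operatorname{dist}(K,K')\le t_1h_K$ implies
$$
h_K^{-1}\|v_K-v_{K'}\|_K\lesssim\nu:=\operatorname{osc}_K+\min\big\{R(f,v;\omega(K)),\ h_K^{-1}\|u-v\|_{\omega(K)}\big\}.
$$

*Proof.* **Step 1: compactness.** Fix $n$ and $c>0$. Let the unit ball $U$ be partitioned into at most $n$ measurable sets, each containing a ball of radius $c$. Let $w$ equal $q_i\in\mathbb P_p$ on the $i$-th set, and let $g\in\mathbb P_p$. Suppose that
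$$
|(w,\Delta\varphi)+(g,\varphi)|\le\varepsilon\|D^2\varphi\|_\infty\qquad\text{for all }\varphi\in C_c^\infty(U).
$$
We claim that $\max_i\|q_i-q_1\|_U\le C(n,c,d,p)\,\varepsilon$.

Replacing $(w,g)$ by $(w-q_1,g+\Delta q_1)$, we may assume $q_1=0$. If the claim fails, there is a sequence of such configurations with $\max_i\|q_i\|_U=1$ and $\varepsilon\to0$. Pass to a subsequence along which the number of sets is constant, the $q_i$ and the inscribed balls converge, and $w$ converges weakly-$*$ in $L^\infty(U)$.

Testing in the first ball shows that $g\to0$. By Weyl's lemma, the limit of $w$ is therefore harmonic in $U$. It vanishes on one ball and equals a nonzero polynomial on another. This contradicts analyticity.

**Step 2: one interior ball.** Let $g$ attain the minimum in $\operatorname{osc}_K$. Since $N_K\subset D_K$, (4.2) and (4.3) give
$$
|(v,\Delta\varphi)+(g,\varphi)|\lesssim\nu\,h_K^{1+d/2}\|D^2\varphi\|_\infty\qquad\text{for all }\varphi\in C_c^\infty(N_K).
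$$
Let $B(y,2s)\subset N_K$ with $s\approx h_K$, and put $n=\#\omega(K)$. Among the balls $B(y,s+js/n)$, $0\le j\le n$, two consecutive ones meet the same cells. By (C1), each of these cells contains a ball of radius $\approx s$ inside the larger of the two.

Apply Step 1 to that larger ball after rescaling. It shows that the polynomials of any two cells meeting $B(y,s)$ differ by $\lesssim\nu$ in the norm $h_K^{-1}\|\cdot\|_K$.

**Step 3: chaining.** Put $t=t_1h_K$. By (C1), $K$ and $K'$ contain balls of radius $\approx t$ at mutual distance $\lesssim t$. By (Ω1), their centres are joined by a chain of boundedly many overlapping balls $B(y_i,s)$, with $s\approx t$ and $B(y_i,2s)\subset\Omega$. All of them lie within distance $\lesssim t$ of $K$.

These constants do not depend on $t_1$. So we can fix $t_1$ small enough that every $B(y_i,2s)$ lies in $N_K$. Consecutive balls meet a common cell, and Step 2 completes the proof. ∎

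In setting (S) we use instead the nodal averaging operator $J:\mathbb P_p(\mathcal T)\to\mathbb P_p(\mathcal T)\cap H_0^1(\Omega)$. By [11, 14],
$$
h_K^{-2}\|v-Jv\|_K^2+\|\nabla(v-Jv)\|_K^2\lesssim\sum_{K'\in\omega(K)}h_{K'}^{-1}\|[v]\|_{\partial K'}^2. \tag{4.4}
$$

**Proposition 4.3.** In both settings,
$$
R_K(f,v)\lesssim h_K^{-1}\|u-v\|_{\omega(K)}+\operatorname{osc}(\omega(K)), \tag{4.5}
$$
and there is $z\in H^1_0(\Omega)$ with
$$
\|h^{-1}(v-z)\|+\|\nabla(v-z)\|\lesssim R(f,v;\mathcal T)+\operatorname{osc}(\mathcal T). \tag{4.6}
$$

*Proof.* Lemma 4.1(i) bounds the volume term in (4.5). In setting (S), Lemma 4.1(ii) on each face bounds the other terms, and $z=Jv$ satisfies (4.6). It remains to treat setting (P).

*Proof of (4.5).* On $\partial K\cap\partial K'$, all jumps are traces of the polynomial $v_K-v_{K'}$ or of its derivatives. Lemma 4.2 and the bound $|\partial K|\lesssim h_K^{d-1}$ control them.

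Let $F$ be a facet of $\Omega$ meeting $\overline K$. By (Ω3), there is a half-ball on $F$ of radius $\approx h_K$ within distance $t_1h_K$ of $K$. Apply Lemma 4.1(ii) there with $w=v_K$. Lemma 4.2 controls $v-v_K$ on the half-ball. Lemma 4.1(i) controls $f+\Delta v_K=(f-g)+(g+\Delta v_K)$, where $g$ attains $\operatorname{osc}_K$.

Thus the restriction of $v_K$ to the hyperplane of $F$ is controlled on a disc of radius $\approx h_K$. Being a polynomial, it is also controlled on $F\cap\partial K$, together with its tangential gradient. Sum over the finitely many facets.

*Proof of (4.6).* Fix a small $t_2<t_1/2$. Cover each $\overline K$ by boundedly many balls of radius $t_2h_K/2$ centred in $\overline K$. Let $B_i$ be the doubled balls, with centres $x_i$, associated cells $K_i$, and $h_i=h_{K_i}$. By the patch properties, there is a Lipschitz partition of unity $\psi_i$ on $\overline\Omega$, subordinate to the $B_i$, with bounded overlap and $|\nabla\psi_i|\lesssim h_i^{-1}$.

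Put $\nu_i=R(f,v;\omega(K_i))+\operatorname{osc}_{K_i}$. Lemma 4.2 and the boundary jump terms in $R$ give
$$
h_i^{-1/2}\|v_{K_i}\|_{\partial\Omega\cap B(x_i,t_1h_i)}\lesssim\nu_i.
$$
By (Ω3) and equivalence of norms on each facet,
$$
|v_{K_i}|+h_i|\nabla_tv_{K_i}|\lesssim\nu_ih_i^{1-d/2}\qquad\text{on }\partial\Omega\cap B(x_i,t_1h_i/2).
$$
For $t_2$ small, (Ω2) shows that the restriction of $v_{K_i}$ to $\partial\Omega\cap B_i$ has Lipschitz constant $\lesssim\nu_ih_i^{-d/2}$. McShane's extension and truncation give a function $m_i$ on $\mathbb R^d$ that equals $v_{K_i}$ on this set and satisfies
$$
|m_i|+h_i|\nabla m_i|\lesssim\nu_ih_i^{1-d/2}.
$$
If the set is empty, take $m_i=0$.

Then $z=\sum_i\psi_i(v_{K_i}-m_i)$ belongs to $H_0^1(\Omega)$. On a cell $K$ we have $v-z=\sum_i\psi_i(v_K-v_{K_i}+m_i)$. Lemma 4.2 and bounded overlap give (4.6). ∎

**Proof of Theorem 2.** Take $z$ from (4.6) for $v=u_{\mathcal T}$, and put $w=u-z\in H_0^1(\Omega)$. Let $\bar w$ be its cellwise mean. The discrete equation gives $\operatorname{Res}(u_{\mathcal T};\bar w)=0$. By (4.1), (C2) and (4.6),
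$$
\|\nabla w\|^2=\operatorname{Res}(u_{\mathcal T};w-\bar w)+(\nabla(u_{\mathcal T}-z),\nabla w)\lesssim\eta(\mathcal T)\|\nabla w\|.
$$
The jumps of $u_{\mathcal T}$ are part of $\eta$. Hence
$$
|||u-u_{\mathcal T}|||+\operatorname{osc}(\mathcal T)\lesssim\eta(\mathcal T). \tag{4.7}
$$
For the lower bound, add to $v$ the cellwise mean of $u-v$. This changes neither side of the claimed inequality. Now apply (4.5) with $\tau=1$, followed by (C2). ∎

The same proof gives (4.7) in setting (S). For the conforming method, $\bar w$ is replaced by the Scott–Zhang interpolant, as usual.

## 5. Localization of the indicators

Let $\Pi_K$ be the $L^2(K)$ projection onto $\mathbb P_p$. For every $K\in\mathcal D$, define the mesh-independent number $b_K\ge0$ by
$$
b_K^2=h_K^{-2}\|u-\Pi_Ku\|_K^2+\operatorname{osc}_K^2 .
$$

Give $\mathbb R^d\times(0,\infty)$ the hyperbolic metric, with line element $|d(x,s)|/s$, and identify $K$ with $(x_K,h_K)$. We need two facts.

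* If $s'\le s$ and $|x-x'|\le As$, then $(x,s)$ and $(x',s')$ have distance at most $A+\log(s/s')$.
* By sparseness, a closed hyperbolic ball of radius $m$ contains at most $N(m)<\infty$ cells of $\mathcal D$.

For a set $X$, let $X^m$ be its closed $m$-neighbourhood. For a vector $y$ indexed by a sparse family, let $|y|$ be its $\ell^2$ norm, and let $|y|_X$ be the norm of the entries located in $X$.

For vectors depending on $\mathcal T$ and $f$, write $y\preceq y'$ if two conditions hold. First, $|y|\lesssim|y'|$. Second, for every $\varepsilon>0$ there are $m$ and $C_\varepsilon$, independent of $\mathcal T$ and $f$, such that
$$
|y|_X\le C_\varepsilon|y'|_{X^m}+\varepsilon|y'|\qquad\text{for all }X.
$$
This relation is transitive: choose the second tolerance after the first constant. It is also stable under sums on the left.

**Theorem 5.1 (localization).** On every mesh $\mathcal T$ of either setting, $(\eta_K)_{K\in\mathcal T}\preceq(b_K)_{K\in\mathcal T}$.

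The proof uses almost diagonal matrices in the sense of Frazier and Jawerth [12]. It also uses a multilevel frame of BPX type and the Richardson iteration in frame coordinates, as in [19]. Deriving decay of an inverse from polynomial approximation goes back to [6].

Call a matrix indexed by two sparse families *almost diagonal* if
$$
|M_{\lambda\mu}|\lesssim\left(\frac{\min(s_\lambda,s_\mu)}{\max(s_\lambda,s_\mu)}\right)^{1+d/2},
$$
and $M_{\lambda\mu}=0$ unless $|x_\lambda-x_\mu|\lesssim\max(s_\lambda,s_\mu)$.

**Lemma 5.2.** If $M$ is almost diagonal, then $\|M\|\lesssim1$ and
$$
|My|_X\le\|M\|\,|y|_{X^m}+Ce^{-m}|y|. \tag{5.1}
$$
In particular, $My\preceq y$.

*Proof.* Let $M_j$ keep the entries with $\lfloor\log_2(s_\lambda/s_\mu)\rfloor=j$. For $j\ge0$, it has $\lesssim2^{jd}$ nonzero entries per row and $\lesssim1$ per column, each of size $\lesssim2^{-j(1+d/2)}$. For $j<0$, rows and columns exchange roles. Schur's test gives $\|M_j\|\lesssim2^{-|j|}$, so $\|M\|\lesssim 1$.

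The matrix $M_j$ only connects points at distance at most $|j|\log2+C$. Therefore the part of $y$ outside $X^m$ contributes $\lesssim e^{-m}|y|$ on $X$. ∎

Write $K\prec\lambda$ if $h_K+|x_K-x_\lambda|\le Cs_\lambda$, for a sufficiently large fixed $C$.

**Lemma 5.3 (a frame).** There is a finite family $\varphi_\lambda\in V_{\mathcal T}$, located at a sparse family of points, with the following properties.

**(F1)** Both $\langle\varphi_\lambda\rangle_K$ and $R_K(0,\varphi_\lambda)$ vanish unless $K\prec\lambda$, and
$$
\langle\varphi_\lambda\rangle_K\lesssim(h_K/s_\lambda)^{d/2-1},\qquad R_K(0,\varphi_\lambda)\lesssim(h_K/s_\lambda)^{d/2+1}.
$$

**(F2)** For every $v\in V_{\mathcal T}$,
$$
|(f,\varphi_\lambda)-a(v,\varphi_\lambda)|\lesssim\sum_{K\prec\lambda}(h_K/s_\lambda)^{d/2+1}\big(R_K(f,v)+h_K^{-1}\|u-v\|_K\big).
$$

**(F3)** Every $v\in V_{\mathcal T}$ can be written as $\sum_\lambda c_\lambda\varphi_\lambda$ with $|c|\lesssim|||v|||$.

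*Proof.* The family has two kinds of members.

**Local functions.** For dG, take an orthogonal basis of $\mathbb P_p$ on each $K$, scaled so that $\|\varphi\|_K=h_K$, and locate it at $(x_K,h_K)$. For the conforming method, take each nodal basis function, multiply it by $h_K^{1-d/2}$, and locate it at $(x_K,h_K)$, where $K$ is a cell in its support.

Inverse inequalities give (F1), and (4.2) gives (F2). Every $y\in V_{\mathcal T}$ is a combination of local functions with coefficient norm $\lesssim\|h^{-1}y\|$.

**Coarse functions.** Let $\beta\in C^2(\mathbb R^d)$ be the centred tensor-product cubic B-spline. For $\lambda=(j,i)\in\mathbb Z\times\mathbb Z^d$, put
$$
s_\lambda=2^{-j},\qquad x_\lambda=s_\lambda i,\qquad\beta_\lambda(x)=s_\lambda^{1-d/2}\beta(2^jx-i),\qquad Q_\lambda=\operatorname{supp}\beta_\lambda .
$$
Call $\lambda$ *interior* if $Q_\lambda\subset\Omega$. Call an interior index *resolved* if some cell $K$ with $\overline K\cap Q_\lambda\ne\emptyset$ has $h_K\le s_\lambda$, and *unresolved* otherwise.

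There are finitely many resolved indices. For a resolved $\lambda$, Lemma 3.1 shows that all cells touching $Q_\lambda$, and their neighbours, satisfy $K\prec\lambda$.

For each resolved $\lambda$ we define a piecewise affine function $\varphi_\lambda\in V_{\mathcal T}$. For dG, it equals on $K$ the first-order Taylor polynomial of $\beta_\lambda$ at $x_K$. For the conforming method, it is the vertex interpolant of $\beta_\lambda$. Since $|D^2\beta_\lambda|\lesssim s_\lambda^{-1-d/2}$,
$$
|\beta_\lambda-\varphi_\lambda|+h_K|\nabla(\beta_\lambda-\varphi_\lambda)|\lesssim h_K^2s_\lambda^{-1-d/2}\qquad\text{on }K. \tag{5.2}
$$
The function $\beta_\lambda$ and its gradient have no jumps, so (F1) follows. For (F2), write $\varphi_\lambda=\beta_\lambda+(\varphi_\lambda-\beta_\lambda)$. Apply (4.3) to the first part, and (4.2) with (5.2) to the second.

**A decomposition of $H^1_0(\Omega)$.** Let $z\in H_0^1(\Omega)$, extended by zero. Put
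$$
\tilde z_j(x)=\sum_i\big(\text{mean of }z\text{ over }Q_{(j,i)}\big)\,\beta(2^jx-i).
$$
This operator is local, is $L^2$-stable, and reproduces affine functions. So Lemma 3.3 gives $\sum_j4^j\|z-\tilde z_j\|_{\mathbb R^d}^2\lesssim\|\nabla z\|^2$.

Let $z_j$ keep only the interior terms of $\tilde z_j$. The discarded terms involve $z$ only within distance $C2^{-j}$ of $\partial\Omega$. Hardy's inequality gives
$$
\sum_j4^j\|\tilde z_j-z_j\|_{\mathbb R^d}^2\lesssim\|z/\operatorname{dist}(\cdot,\partial\Omega)\|^2\lesssim\|\nabla z\|^2 .
$$
We have $z_j=0$ for very negative $j$, and $z_j\to z$ in $L^2$ as $j\to\infty$.

Each B-spline is a combination of B-splines of the next level supported in its own support. Hence $z_j-z_{j-1}$ is a combination of interior B-splines of level $j$. The $L^2$-stability of each level now gives
$$
z=\sum_{\lambda\text{ interior}}c_\lambda\beta_\lambda\ \text{ in }L^2,\qquad|c|^2\lesssim\sum_j4^j\|z_j-z_{j-1}\|^2\lesssim\|\nabla z\|^2. \tag{5.3}
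$$

**Proof of (F3).** Apply (4.6) with $f=0$. Since $R(0,v;\mathcal T)\lesssim|||v|||$, we obtain $z\in H_0^1(\Omega)$ with
$$
\|\nabla z\|+\|h^{-1}(v-z)\|\lesssim|||v|||.
$$
Expand $z$ by (5.3) and put $y=v-\sum_{\lambda\text{ resolved}}c_\lambda\varphi_\lambda\in V_{\mathcal T}$. Then
$$
y=(v-z)+\sum_\lambda c_\lambda e_\lambda,
$$
where $e_\lambda=\beta_\lambda-\varphi_\lambda$ for resolved indices and $e_\lambda=\beta_\lambda$ for unresolved ones. On the support of $e_\lambda$ we have $h\lesssim s_\lambda$ in the first case and $h>s_\lambda$ in the second. Using (5.2), in both cases
$$
h^{-1}|e_\lambda|\lesssim\min(h/s_\lambda,\,s_\lambda/h)\,s_\lambda^{-d/2}\,\mathbf 1_{B(x_\lambda,Cs_\lambda)}.
$$
These balls have bounded overlap on each level, and the minimum is summable over the levels. By Cauchy–Schwarz,
$$
h^{-2}\Big|\sum_\lambda c_\lambda e_\lambda\Big|^2\lesssim\sum_\lambda c_\lambda^2s_\lambda^{-d}\,\mathbf 1_{B(x_\lambda,Cs_\lambda)}.
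$$
Integration gives $\|h^{-1}y\|\lesssim|||v|||$. Expanding $y$ in local functions proves (F3). ∎

**Proof of Theorem 5.1.** Here $b$ denotes $(b_K)_{K\in\mathcal T}$.

*Step 1: a local approximation.* Let $\Pi u$ be the cellwise projection of $u$. Put $v=\Pi u$ for dG and $v=J\Pi u$ for the conforming method. Let
$$
\xi_K=R_K(f,v)+h_K^{-1}\|u-v\|_K.
$$
By (4.5), (4.4) and inverse inequalities, $\xi_K$ is bounded by a constant times the $\ell^2$ norm of $b$ over at most three layers of patches around $K$. These cells lie at bounded hyperbolic distance from $K$. Hence $\xi\preceq b$.

Put $w=u_{\mathcal T}-v$ and
$$
g_\lambda=a(w,\varphi_\lambda)=(f,\varphi_\lambda)-a(v,\varphi_\lambda).
$$
By (F2) and Lemma 5.2, $g\preceq\xi$.

*Step 2: the Gram matrix.* Let $A_{\lambda\mu}=a(\varphi_\lambda,\varphi_\mu)$. For $s_\mu\le s_\lambda$, (F1) and (4.2) with $f=0$ give
$$
|A_{\lambda\mu}|\lesssim s_\lambda^{-1-d/2}s_\mu^{1-d/2}\sum_{K\prec\lambda,\ K\prec\mu}h_K^d\lesssim(s_\mu/s_\lambda)^{1+d/2}.
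$$
The sum is empty unless $|x_\lambda-x_\mu|\lesssim s_\lambda$. Since $A$ is symmetric, it is almost diagonal, and $\|A\|\le a_1$ for a constant $a_1$.

By (2.2), $A$ is positive semidefinite, and its kernel is the kernel of $c\mapsto\sum c_\lambda\varphi_\lambda$. A vector $c\perp\ker A$ is thus the shortest coefficient vector of the function it represents. By (F3) and (2.2), it satisfies $c^\top Ac\ge a_0|c|^2$ for a constant $a_0\in(0,a_1]$.

*Step 3: inversion.* Write $w=\sum c_\lambda\varphi_\lambda$ with $c\perp\ker A$. Then $Ac=g$ and $|c|\le|g|/a_0$. The matrix $Z=I-A/a_1$ is almost diagonal and has $\|Z\|\le1$. For every $n$,
$$
c=a_1^{-1}\sum_{i<n}Z^ig+Z^nc,\qquad|Z^nc|\le(1-a_0/a_1)^n|c|.
$$
Iterating (5.1) gives $|Z^ig|_X\le|g|_{X^{im}}+Cie^{-m}|g|$. Therefore
$$
|c|_X\lesssim n|g|_{X^{nm}}+\big(n^2e^{-m}+(1-a_0/a_1)^n\big)|g|.
$$
Choosing first $n$ and then $m$ large shows that $c\preceq g$.

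*Step 4: the indicators.* We have $R_K(0,w)\le\sum_\lambda R_K(0,\varphi_\lambda)|c_\lambda|$. By (F1) and Lemma 5.2, $(R_K(0,w))_K\preceq c$. Finally,
$$
\eta_K\le\xi_K+R_K(0,w)+\operatorname{osc}_K,
$$
and each of these three vectors is $\preceq b$. ∎

## 6. Proof of Theorem 1

For a partition $\mathcal P\subset\mathcal D$, let $\mathcal D(\mathcal P)$ consist of its cells and all their descendants. We first show that
$$
b(\mathcal D(\mathcal P))\lesssim E(\mathcal P). \tag{6.1}
$$

Fix $K\in\mathcal P$. Choose $q$ attaining the minimum in $E_K$, normalized so that $u-q$ has mean zero on $K$. Extend $u-q$ from $K$ by (C2) and apply Lemma 3.3. Since $p\ge1$, this gives
$$
\sum_{K'\in\mathcal D,\ K'\subset K}h_{K'}^{-2}\|u-\Pi_{K'}u\|_{K'}^2\lesssim E_K^2 .
$$
Next, sparseness gives, for every $t>0$,
$$
\sum_{K'\in\mathcal D,\ h_{K'}\le t}h_{K'}^2\mathbf 1_{D_{K'}}\lesssim t^2. \tag{6.2}
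$$
We have $D_{K'}\subset D_K$ for $K'\subset K$. Using the polynomial that attains $\operatorname{osc}_K$ on each $D_{K'}$, we obtain $\sum_{K'\subset K}\operatorname{osc}_{K'}^2\lesssim\operatorname{osc}_K^2$. This proves (6.1).

### Part (a)

Put $\mathcal D_k=\mathcal D(\mathcal T_k)$. These sets decrease with $k$. Theorem 5.1, (6.1) and (4.7) give
$$
\eta_k\lesssim b(\mathcal T_k)\le b(\mathcal D_k)\lesssim E(\mathcal T_k)\le|||u-u_k|||+\operatorname{osc}(\mathcal T_k)\lesssim\eta_k. \tag{6.3}
$$
This proves (a).

Theorem 5.1 now takes the following form. For every $\varepsilon>0$ there are $m$ and $C_\varepsilon$ such that
$$
\eta_k(S)\le C_\varepsilon\,b(\mathcal T_k\cap S^m)+\varepsilon\eta_k\qquad\text{for all }k\text{ and all }S\subset\mathcal T_k. \tag{6.4}
$$

### Part (b)

Apply (6.4) with $S=\mathcal M_k$ and $\varepsilon=\theta/2$. The marking criterion gives
$$
\eta_k\lesssim b(\mathcal T_k\cap\mathcal M_k^m).
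$$
No cell is marked twice. So each cell belongs to at most $N(m)$ of the sets $\mathcal M_k^m$. For every $\ell$, it follows that
$$
\sum_{k\ge\ell}\eta_k^2\lesssim N(m)\,b(\mathcal D_\ell)^2\lesssim\eta_\ell^2 .
$$
Write this as $\Sigma_\ell\le C_1\eta_\ell^2$, where $\Sigma_\ell$ is the sum on the left and $C_1>1$. Then $\Sigma_{\ell+1}\le(1-1/C_1)\Sigma_\ell$. Hence
$$
\eta_{\ell+n}^2\le C_1(1-1/C_1)^n\eta_\ell^2 .
$$

### The counting argument

We claim that, for every finite set $X\subset\mathcal D$,
$$
\#\mathcal T_k-\#\mathcal T_0\ge C\,\#X\quad\Longrightarrow\quad\eta_k\lesssim\delta:=b(\mathcal D\setminus X). \tag{6.5}
$$
For $X=\emptyset$ this follows from (6.3), so assume $X\ne\emptyset$.

Put $\varepsilon=\frac13\sqrt{1-\theta^2}$, and take $m$ and $C_\varepsilon$ from (6.4). By (6.3) and part (b), there is a fixed $n$ such that
$$
C_\varepsilon b(\mathcal D_{j+n})\le\varepsilon\eta_j\qquad\text{for all }j.
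$$
Define
$$
X_j=X\cap(\mathcal T_j\setminus\mathcal T_{j+n}).
$$
The cells of $X_j$ are subdivided in one of the steps $j,\dots,j+n-1$. Each cell is subdivided at most once, so
$$
\sum_j\#X_j\le n\,\#X. \tag{6.6}
$$

Call step $j$ *early* if $\varepsilon\eta_j>C_\varepsilon\delta$. For an early step, let $S=\mathcal T_j\setminus X_j^m$. The set $S^m$ contains no cell of $X_j$. So every cell of $\mathcal T_j\cap S^m$ lies outside $X$ or belongs to $\mathcal T_{j+n}$. By (6.4),
$$
\eta_j(S)\le C_\varepsilon\delta+C_\varepsilon b(\mathcal D_{j+n})+\varepsilon\eta_j\le\sqrt{1-\theta^2}\,\eta_j .
$$
Thus the complementary set $\mathcal T_j\cap X_j^m$ satisfies the Dörfler criterion. By the choice of $\mathcal M_j$,
$$
\#\mathcal M_j\le C_{\rm mark}N(m)\,\#X_j .
$$

If all steps $j<k$ are early, then (2.1) and (6.6) give
$$
\#\mathcal T_k-\#\mathcal T_0\le C_{\rm cl}C_{\rm mark}N(m)\,n\,\#X .
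$$
Take $C$ in (6.5) larger than this constant. Then some step $j<k$ is not early, and part (b) gives $\eta_k\lesssim\eta_j\lesssim\delta$. This proves (6.5).

### Part (c)

Take $X=\mathcal D\setminus\mathcal D(\mathcal P)$. These are the cells subdivided in passing from $\mathcal T_0$ to $\mathcal P$, so $\#X\le\#\mathcal P-\#\mathcal T_0$. Now combine (6.5), (6.1) and part (a).

### Part (d)

Let $\mathcal P$ be any graded partition, and form the patches $\omega(P)$ in $\mathcal P$. Fix a small $t>0$. Let $X$ be the set of $K\in\mathcal D$ such that $h_K>th_P$ for every $P\in\mathcal P$ meeting $K$.

The cells of $\mathcal D$ containing a given point have geometrically decreasing sizes. Therefore
$$
\#X=\int_\Omega\sum_{K\in X}h_K^{-d}\mathbf 1_K\lesssim\sum_{P\in\mathcal P}|P|\,(th_P)^{-d}=t^{-d}\,\#\mathcal P .
$$

Assign each $K\notin X$ to a cell $P$ that meets it and satisfies $h_K\le th_P$. If $t$ is small enough, $D_K$ lies within distance $t_1h_P/2$ of $P$, where $t_1$ comes from Lemma 4.2 for $\mathcal P$. In particular, $D_K\subset D_P$. By (6.2), the squared oscillations of the cells assigned to $P$ sum to $\lesssim\operatorname{osc}_P^2$.

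By (C2) and an inverse inequality,
$$
h_P^{-1}\|u-\Pi_Pu\|_P+\|\nabla(u-\Pi_Pu)\|_P\lesssim E_P.
$$
Apply Lemma 4.2 to the cellwise projection of $u$ on $\mathcal P$. Whenever $\operatorname{dist}(P,P')\le t_1h_P$, it gives
$$
h_P^{-1}\|\Pi_Pu-\Pi_{P'}u\|_P\lesssim E(\omega(P)).
$$

Let $\chi$ be a cutoff that equals $1$ within distance $t_1h_P/2$ of $P$, vanishes beyond distance $t_1h_P$, and satisfies $|\nabla\chi|\lesssim h_P^{-1}$. The last two displays give
$$
\|\chi(u-\Pi_Pu)\|_{H^1(\Omega)}\lesssim E(\omega(P)).
$$
Extend this function from the Lipschitz domain $\Omega$ to $H^1(\mathbb R^d)$ and apply Lemma 3.3. We obtain
$$
\sum_{K\text{ assigned to }P}h_K^{-2}\|u-\Pi_Ku\|_K^2\lesssim E(\omega(P))^2 .
$$
Summing over $P$ yields $b(\mathcal D\setminus X)\lesssim E(\mathcal P)$. Now (6.5) and part (a) prove (d). ∎

**Remark.** After (6.3) and (6.4), the proof uses nothing else about the indicators. So Theorem 1 also holds when marking uses any indicators $\eta'$ with $\eta'_K\lesssim\eta_K$ and $\eta'(\mathcal T)\gtrsim\eta(\mathcal T)$. For $p=1$ and $\kappa=t_0$, we have
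$$
\operatorname{osc}_K\le h_K\|f\|_{D_K}\lesssim R(f,u_{\mathcal T};\omega(K)).
$$
Thus, for $p=1$, the unmodified estimator of [5] may be used on polytopic meshes.

## 7. Efficiency fails with cellwise oscillation

**Proposition 7.1.** Let $d=2$ and $p=5$. There are meshes $\mathcal T_\delta$, each consisting of two polygons uniformly star-shaped with respect to balls, and cellwise polynomial data $f$ of degree 3, such that the dG solutions satisfy
$$
\|[\partial_nu_{\mathcal T_\delta}]\|_{\Gamma\cap\Omega}\gtrsim\delta,\qquad|||u-u_{\mathcal T_\delta}|||\lesssim\delta^{3/2}\qquad\text{as }\delta\to0 .
$$
The cellwise oscillation is zero. Hence the lower bound of Theorem 2 is false with $D_K=K$.

*Proof.* Let $\Omega=(-1,1)^2$ and $1/\delta\in\mathbb N$. Let $\psi\neq0$ be continuous, piecewise linear and 1-periodic, with mean zero and $|\psi'|\le1/10$. The graph $\gamma$ of $\psi_\delta(x_1)=\delta\psi(x_1/\delta)$ splits $\Omega$ into an upper cell $K_+$ and a lower cell $K_-$. They are star-shaped with respect to the balls $B((0,\pm\frac12),\frac14)$. Put
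$$
q=x_2^2(1-x_2)(1-x_1^2),\qquad v=q\mathbf 1_{K_+},\qquad f=-(\Delta q)\mathbf 1_{K_+}.
$$
The volume residual of $v$ vanishes, and $v=0$ on $\partial\Omega$. On $\gamma$,
$$
[v]=O(\delta^2),\qquad[\partial_nv]\,ds=\big(-2\psi_\delta(x_1)(1-x_1^2)+O(\delta^2)\big)\,dx_1 .
$$
In particular, $\|[\partial_nv]\|_\gamma\approx\delta$.

Let $\varphi\in V_{\mathcal T_\delta}$ with $|||\varphi|||=1$. Its two polynomials have uniformly bounded coefficients. So $\{\varphi\}$ is uniformly bounded and Lipschitz along $\gamma$. Since $\psi_\delta$ has a primitive of size $O(\delta^2)$, we get $\int_\gamma[\partial_nv]\{\varphi\}=O(\delta^2)$. Hence $(f,\varphi)-a(v,\varphi)=O(\delta^2)$.

Coercivity gives $|||u_{\mathcal T_\delta}-v|||\lesssim\delta^2$. With an inverse inequality, this proves the first claim.

For the second claim, let $u_0=q\mathbf 1_{\{x_2>0\}}\in H^2(\Omega)\cap H_0^1(\Omega)$. On the strip $|x_2|<\delta$ we have $|\nabla q|\lesssim\delta$. Therefore $|||u_0-v|||\lesssim\delta^{3/2}$. Moreover,
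$$
-\Delta(u-u_0)=-\zeta\Delta q,\qquad\zeta=\mathbf 1_{K_+}-\mathbf 1_{\{x_2>0\}}.
$$
The function $\zeta$ is supported in the strip and has mean zero on each box $(i\delta,(i+1)\delta)\times(-\delta,\delta)$. Poincaré's inequality on these boxes gives, for $w\in H_0^1(\Omega)$,
$$
|(\zeta,w\Delta q)|\lesssim\delta\|\zeta\|\,\|\nabla(w\Delta q)\|\lesssim\delta^{3/2}\|\nabla w\| .
$$
Thus $\|\nabla(u-u_0)\|\lesssim\delta^{3/2}$. The triangle inequality finishes the proof. ∎
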